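\documentclass[a4paper,10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\XN}{\mathcal{X}_N}
\newcommand{\Leb}{\mathcal{L}^d}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

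\title{Global Smooth Solutions of the Vlasov--Monge--Amp\`ere System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The Vlasov--Monge--Amp\`ere system is a kinetic approximation of the incompressible Euler equations in which the force is an optimal transport displacement. Brenier and Loeper constructed weak solutions for all times and smooth solutions for short times in 2004. We prove that on the torus, in every dimension, each positive $C^1$ initial distribution with algebraic decay in velocity gives rise to a global classical solution, which is unique among weak solutions. There is no smallness or symmetry assumption. For data which are allowed to vanish, a classical solution can end only through the formation of vacuum. As a consequence, Brenier's particle scheme converges on every bounded time interval when the limiting datum is positive. The main step is a Dini modulus of continuity for the spatial density which does not depend on the Lipschitz norm of the force.
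\end{abstract}

\noindent{\small\textit{2020 Mathematics Subject Classification.} 35Q83, 35J96, 49Q22.\\
\textit{Key words and phrases.} Vlasov equation; Monge--Amp\`ere equation; global regularity; optimal transport; Schauder fixed point theorem.}

\section{Introduction}

The Vlasov--Monge--Amp\`ere system (VMA for short) describes particles which are tied by springs to a uniform background, the springs being reassigned at each instant so that their total energy is least. It was introduced by Brenier and Loeper \cite{BL04} as a geometric approximation of the Euler equations, and it is a fully nonlinear counterpart of the Vlasov--Poisson system of plasma physics. On the torus $\T^d=\R^d/\Z^d$, the unknowns are a probability density $f(t,x,v)$ on $\T^d\times\R^d$ and a potential $\vp(t,x)$ of zero mean. The density obeys
\begin{equation}\label{eq:V}
\left\{
\begin{array}{l}
\partial_t f+v\cdot\nabla_x f+\nabla\vp\cdot\nabla_v f=0,\vspace{2mm}\\
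f(0,\cdot,\cdot)=f_0,
\end{array}\right.
\end{equation}
and at each time the potential is determined by
\begin{equation}\label{eq:MA}
\left\{
\begin{array}{l}
\displaystyle\det(I+D^2\vp)=\rho:=\int_{\R^d}f\,dv,\vspace{2mm}\\
I+D^2\vp\geq 0 .
\end{array}\right.
\end{equation}
In \cite{BL04} the force carries a factor $\varepsilon^{-2}$. The substitution $f\mapsto\varepsilon^df(t/\varepsilon,x,\varepsilon v)$ restores this factor, so our results hold for each fixed $\varepsilon>0$.

The question we settle is whether smooth solutions of VMA stay smooth for all time. We show that they do, in every dimension, provided that no vacuum forms, and that vacuum never forms when $f_0$ is positive.

\subsection{Lagrangian and particle formulations}\label{sec:forms}

Write $\Phi:=\vp+\frac12|x|^2$, and let $\Leb$ be Lebesgue measure on $\T^d$. System \eqref{eq:MA} says that $\Phi$ is convex and that $\nabla\Phi$ is the optimal map from $\rho$ to $\Leb$ for the quadratic cost. The characteristics of \eqref{eq:V} solve
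\[
\ddot X=\nabla\Phi(t,X)-X .
\]
This is the second order analogue of the semi-geostrophic equations in dual variables, whose characteristics solve $\dot X=J(X-\nabla\Phi(t,X))$ for a constant skew-symmetric matrix $J$.

Replacing $\Leb$ by $n$ points $y_1,\dots,y_n\in\T^d$ gives the particle scheme of Brenier \cite{Bre00}, namely
\begin{equation}\label{eq:particles}
\ddot x_i=\hat y_i-x_i,\qquad i=1,\dots,n.
\end{equation}
Here $(\hat y_1,\dots,\hat y_n)$ minimises $\sum_i|x_i-\hat y_i|^2$ among all choices $\hat y_i\in y_{\sigma(i)}+\Z^d$, with $\sigma$ a permutation. By a solution of \eqref{eq:particles} we mean a collection of $C^{1,1}$ curves which satisfy it, for some minimiser, at almost every time.

\subsection{Brief Review of Existence Results for VMA}

The basic existence theory is due to Brenier and Loeper, and may be summarised as follows.

\begin{thm*}[\cite{BL04}]
Bounded initial distributions of finite energy give rise to global weak solutions of VMA. If $f_0$ is Lipschitz, has compact support in $v$, and has spatial density bounded away from zero, then there is a Lipschitz solution on some time interval $[0,T]$.
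\end{thm*}

The same paper derives the Euler equations from VMA as $\varepsilon\to0$. Solutions with a single velocity at each point obey the Euler--Monge--Amp\`ere system. They were studied by Loeper \cite{Loe05}, and in the radial case by Tadmor and Tan \cite{TT22}, who found a threshold between global regularity and blow-up. To our knowledge, neither global regularity nor global uniqueness has been proved for large data for the kinetic system in any dimension $d\geq2$. When $d=1$, VMA is the Vlasov--Poisson system.

For Vlasov--Poisson in three dimensions, global regularity was proved by Pfaffelmoser \cite{Pfa92} and by Lions and Perthame \cite{LP91}, and on the torus by Batt and Rein \cite{BR91}. The task there is to bound $\rho$, since a bounded density produces a log-Lipschitz force. For VMA the difficulty lies elsewhere. The force is always bounded, so a bound on $\rho$ is immediate. However, two-sided bounds on $\rho$ only place $\nabla\vp$ in $C^{0,\alpha}\cap W^{1,p}$ for some $\alpha>0$ and $p>1$, and the examples of Wang \cite{Wan95} show that no more can be expected. Moreover, the Schauder estimate for the Monge--Amp\`ere equation depends superlinearly on the H\"older norm of $\rho$ \cite{FJM16}. The usual Gr\"onwall argument therefore closes only for a short time. The same obstacle limits the classical theory of the semi-geostrophic equations \cite{Loe06}.

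\subsection{Main Result}

Throughout, $d\geq1$ and $N>d+2$ are fixed, and $\jv:=(1+|v|^2)^{1/2}$. We let $\XN$ be the space of $g\in C^1(\T^d\times\R^d)$ for which
\[
\|g\|_N:=\sup_{x,v}\,\jv^N\big(|g(x,v)|+|\nabla_{x,v}g(x,v)|\big)<\infty .
\]
A \emph{classical solution} on $[0,T)$ is a pair $f\in C^1([0,T)\times\T^d\times\R^d)$, $\vp\in C([0,T);C^2(\T^d))$ which satisfies \eqref{eq:V} and \eqref{eq:MA} pointwise, with $\rho>0$ and with $\|f(t)\|_N$ locally bounded in $t$.

A \emph{weak solution} is a narrowly continuous curve of probability densities $f(t)$, with locally bounded kinetic energy, which satisfies \eqref{eq:V} in the sense of distributions. In this case \eqref{eq:MA} is understood to mean that $\vp(t)$ is periodic, $\vp(t)+\frac12|x|^2$ is convex, and $\id+\nabla\vp(t)$ pushes $\rho(t)$ forward to $\Leb$. Classical solutions are weak solutions.

\begin{thm}[Global existence and uniqueness of classical solutions of VMA]\label{thm:main}
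Let $f_0\in\XN$ be an everywhere positive probability density. Then VMA has a classical solution on $[0,\infty)$ with datum $f_0$, and every weak solution with this datum coincides with it. If $f_0$ is smooth and all its derivatives decay faster than any power of $|v|$, then $f$ and $\vp$ are $C^\infty$ in all their variables.
\end{thm}

This covers, for instance, every local Maxwellian with smooth positive density and temperature and smooth mean velocity. We deduce it from the next result, which also applies to data of compact support in $v$.

\begin{thm}[Vacuum is the only obstruction]\label{thm:vac}
Let $f_0\in\XN$ be a probability density with $\rho_0:=\int f_0\,dv>0$ on $\T^d$. There is a maximal classical solution on an interval $[0,T^*)$, with $T^*>0$, and every weak solution with datum $f_0$ coincides with it on that interval. Moreover,
\[
T^*<\infty\quad\Longrightarrow\quad\inf_{[0,T^*)\times\T^d}\rho=0 .
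\]
\end{thm}

We write $W_2$ for the quadratic Wasserstein distance, both on $\T^d$ and on $\T^d\times\R^d$.

\begin{cor}[Convergence of the particle scheme]\label{cor:mf}
Let $f$ be the solution of Theorem \ref{thm:main} and let $T>0$. There is a constant $C$, depending only on $f_0$ and $T$, such that for every $n$ and every solution of \eqref{eq:particles}, the measures $f^n(t):=\frac1n\sum_i\delta_{(x_i(t),\dot x_i(t))}$ and $\nu^n:=\frac1n\sum_i\delta_{y_i}$ satisfy
\[
\sup_{0\leq t\leq T}W_2\big(f^n(t),f(t)\big)\leq C\Big(W_2\big(f^n(0),f_0\big)+W_2\big(\nu^n,\Leb\big)\Big).
\]
\end{cor}

Our fixed point argument resembles the construction of smooth surface semi-geostrophic flows by Lisai and Wilkinson \cite{LW19}. They work in the coordinates of Hoskins \cite{Hos75}, which exchange position for momentum. They then compose the solution operator of a passive transport equation with that of a Monge--Amp\`ere-type problem, and apply Schauder's theorem to the composition. Their set of velocity fields is invariant because the datum is small and the time is short.

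Our scheme is similar, but we obtain invariance from an exchange of coordinates in phase space. Each particle which is at the point $x$ at time $t$ is labelled by an earlier position instead of by its velocity. As for Hoskins' transformation, it is convexity that makes this exchange invertible. The average over velocities which defines $\rho(t,x)$ then becomes an average in space, and spatial averages of $D^2\vp$ are controlled a priori. It follows that, for most velocities, the trajectories through two points at distance $\delta$ remain close. The exceptional velocities have measure $O(|\log\delta|^{-2})$, where the exponent $2$ reflects the fact that the characteristics solve a second order equation. Hence $\rho$ is Dini continuous, which is enough to bound $D^2\vp$.

Several of the tools come from earlier work. Changing variables from velocity to position along characteristics is classical for Vlasov--Poisson \cite{BD85,LP91}. Controlling the separation of trajectories by the maximal function is the method of Crippa and De Lellis \cite{CDL08}, and averaging a rough force along trajectories appears in \cite{CJ10}. The gain of a square root for second order equations was exploited by Miot \cite{Mio16} and Iacobelli \cite{Iac22}. Dini continuity was used by Loeper \cite{Loe06} in the local theory of the semi-geostrophic equations. Our uniqueness argument is of the same type as that of Feldman and Tudorascu \cite{FT17}. The new ingredient is Theorem \ref{thm:modulus} below.

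\subsection{Structure of Paper}

Section \ref{sec:coord} describes the admissible potentials and the transformation of coordinates. In Section \ref{sec:ops} we prove the modulus of continuity of the density and record the elliptic estimates that we need. Section \ref{sec:ex} contains the fixed point argument, the stability estimate and the proofs of the three results above. Section \ref{sec:concl} lists what remains open. Routine estimates for the linear Vlasov equation are collected in Appendix \ref{sec:app}.

\section{Characteristics of an Admissible Potential}\label{sec:coord}

In this section the potential is prescribed and need not solve \eqref{eq:MA}. Functions on $\T^d$ are identified with periodic functions on $\R^d$, and matrices carry the operator norm.

\subsection{Admissible Potentials}

Set $b:=\sqrt d/2$ and
\[
\K:=\Big\{\vp\in C^2(\T^d)\ :\ I+D^2\vp\geq0,\ \int_{\T^d}\vp=0\Big\}.
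\]
This is a closed convex subset of $C^2(\T^d)$, and we give it the induced topology.

\begin{lem}\label{lem:K}
If $\vp\in\K$, then for all $x,y\in\R^d$ and $r>0$,
\begin{gather}
|\nabla\vp(x)|\leq b,\qquad \big(\nabla\vp(x)-\nabla\vp(y)\big)\cdot(x-y)\geq-|x-y|^2,\label{eq:mono}\\
\int_{B_r(x)}|D^2\vp|\leq C_d\,(r^{d-1}+r^d).\label{eq:BV}
\end{gather}
\end{lem}

\begin{proof}
The function $g(s):=\partial_i\vp(x+se_i)$ has period $1$, has zero mean, and satisfies $g'\geq-1$. Integrating $g(s)\geq g(0)-s$ and $g(-s)\leq g(0)+s$ over $0\leq s\leq 1$ gives $|g(0)|\leq\frac12$. This proves the first inequality. The second is the monotonicity of $\id+\nabla\vp$. Finally, the eigenvalues of $D^2\vp$ are at least $-1$, so $|D^2\vp|\leq\Delta\vp+d+1$. The divergence theorem and the bound on $\nabla\vp$ now give \eqref{eq:BV}.
\end{proof}

Let $0<\tau\leq1$ and $\vp\in C([0,\tau];\K)$. For $t\in[0,\tau]$ and $(x,v)\in\R^d\times\R^d$, the \emph{backward characteristic} $Z(s)=Z_t(s;x,v)\in\R^d$ is the solution on $0\leq s\leq t$ of
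\begin{equation}\label{eq:back}
\left\{
\begin{array}{l}
\ddot Z(s)=\nabla\vp(t-s,Z(s)),\vspace{2mm}\\
Z(0)=x,\qquad\dot Z(0)=-v.
\end{array}\right.
\end{equation}
By \eqref{eq:mono},
\begin{equation}\label{eq:free}
|\dot Z(s)+v|\leq bs,\qquad|Z(s)-x+sv|\leq\tfrac12bs^2 .
\end{equation}
For $f_0\in\XN$, the unique $C^1$ solution of \eqref{eq:V} and its spatial density are
\begin{equation}\label{eq:rep}
f_\vp(t,x,v):=f_0\big(Z_t(t;x,v),-\dot Z_t(t;x,v)\big),\qquad\rho_\vp:=\int_{\R^d}f_\vp\,dv .
\end{equation}

\subsection{Transformation of Coordinates}

Fix $t$ and $x$. For $0<s\leq t$, define $H_s:\R^d\to\R^d$ by $H_s(v):=Z_t(s;x,v)$. The next proposition says that $H_s(v)$ can replace $v$ as a coordinate, however large $D^2\vp$ may be.

\begin{pr}\label{pr:H}
For all $v,v'\in\R^d$ and $0<s\leq t$,
\begin{equation}\label{eq:expand}
|H_s(v)-H_s(v')|\geq(\sin s)\,|v-v'| .
\end{equation}
Consequently, if $Q\subset\R^d$ is a cube of side $1$ with centre $v_Q$, and $g\geq0$ is a Borel function on $\R^d$, then
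\begin{equation}\label{eq:change}
\int_Qg(H_s(v))\,dv\leq\frac1{(\sin s)^d}\int_{B_{\sqrt d\,s}(x-sv_Q)}g(y)\,dy .
\end{equation}
\end{pr}

\begin{proof}
Let $v\neq v'$, and put $z(s):=H_s(v)-H_s(v')$ and $r:=|z|$. Then $z(0)=0$ and $|\dot z(0)|=|v-v'|$, so $r>0$ on a maximal interval $(0,s_0)\subset(0,t)$. On this interval, \eqref{eq:mono} gives
\[
\ddot r=\frac{|\dot z|^2-\dot r^2}{r}+\frac{z\cdot\ddot z}{r}\geq-r .
\]
The function $W:=\dot r\sin s-r\cos s$ tends to $0$ as $s\downarrow0$, and $\dot W=(\ddot r+r)\sin s\geq0$. Thus $W\geq0$, which means that $r/\sin s$ is non-decreasing. Its limit at $0$ is $|v-v'|$, so $r\geq|v-v'|\sin s$ on $(0,s_0]$. In particular $r(s_0)>0$, whence $s_0=t$. This proves \eqref{eq:expand}.

It follows that the $C^1$ map $H_s$ is injective and that $|\det DH_s|\geq(\sin s)^d$. By \eqref{eq:free}, every $v\in Q$ satisfies $|H_s(v)-x+sv_Q|\leq bs+\frac12bs^2<\sqrt d\,s$. The change of variables formula yields \eqref{eq:change}.
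\end{proof}

\section{Properties of the Density and of the Monge--Amp\`ere Solution Operator}\label{sec:ops}

The following estimate is the main step of the paper. Its constant involves an $L^p$ norm of $D^2\vp$ with $p$ as close to $1$ as we wish, and does not involve $\|D^2\vp\|_{L^\infty}$.

\begin{thm}\label{thm:modulus}
Let $1<p<\infty$ and $A>0$. There is a constant $C=C(d,N,p,A)$ with the following property. If $0<\tau\leq1$, $f_0\in\XN$, and $\vp\in C([0,\tau];\K)$ satisfies $\|D^2\vp(t)\|_{L^p(\T^d)}\leq A$ for all $t$, then
\begin{equation}\label{eq:modulus}
|\rho_\vp(t,x)-\rho_\vp(t,x')|\leq\frac{C\,\|f_0\|_N}{\log^2\big(e+|x-x'|^{-1}\big)}
\end{equation}
for all $t\in[0,\tau]$ and all $x\neq x'$ in $\R^d$.
\end{thm}

In Sections \ref{sec:hess} and \ref{sec:pf} we assume these hypotheses, and $C$ denotes constants which depend only on $d$, $N$, $p$ and $A$.

\subsection{Analysis of the Hessian along Characteristics}\label{sec:hess}

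Let $Mg(y):=\sup_{r>0}|B_r|^{-1}\int_{B_r(y)}|g|$ be the Hardy--Littlewood maximal function on $\R^d$, and put
\[
\mathsf m(t,y):=M\big(|D^2\vp(t,\cdot)|\big)(y).
\]
The function $\mathsf m$ is bounded and lower semicontinuous. We use two standard facts (see \cite[Appendix A]{CDL08}). The operator $M$ is bounded on $L^q(\R^d)$ for $q>1$, and
\begin{equation}\label{eq:max}
|\nabla\vp(t,y)-\nabla\vp(t,y')|\leq C_d\,\big(\mathsf m(t,y)+\mathsf m(t,y')\big)\,|y-y'| .
\end{equation}
Since $\nabla\vp(t,\cdot)$ is $C^1$, inequality \eqref{eq:max} holds for all $y$ and $y'$, with no exceptional set.

\begin{lem}\label{lem:ball}
For $t\in[0,\tau]$, $y_0\in\R^d$ and $0<R\leq\sqrt d$, one has $\int_{B_R(y_0)}\mathsf m(t,y)\,dy\leq CR^{d-5/4}$.
\end{lem}

\begin{proof}
Write $|D^2\vp(t)|=g_1+g_2$, where $g_1$ is the restriction to $B_{2R}(y_0)$. A ball centred in $B_R(y_0)$ on which $g_2$ does not vanish has radius at least $R$. By \eqref{eq:BV}, it follows that $Mg_2\leq C/R$ on $B_R(y_0)$, so this term contributes at most $CR^{d-1}$.

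For the other term, \eqref{eq:BV} gives $\|g_1\|_{L^1}\leq CR^{d-1}$, and periodicity gives $\|g_1\|_{L^p(\R^d)}\leq C$. Put $\theta:=1/(4d)$ and define $q\in(1,p)$ by $1/q=1-\theta+\theta/p$. Since $|B_R|\leq C$,
\[
\int_{B_R(y_0)}Mg_1\leq C\|Mg_1\|_{L^q}\leq C\|g_1\|_{L^1}^{1-\theta}\|g_1\|_{L^p}^{\theta}\leq CR^{(d-1)(1-\theta)} .
\]
As $(d-1)\theta<\frac14$, the lemma follows.
\end{proof}

\begin{pr}\label{pr:G}
For $t\in[0,\tau]$ and $(x,v)\in\R^d\times\R^d$, set
\[
G_t(x,v):=\int_0^t\sqrt s\;\mathsf m\big(t-s,Z_t(s;x,v)\big)\,ds .
\]
Then $\int_{\R^d}G_t(x,v)\jv^{-N}dv\leq C$ for every $t$ and every $x$.
\end{pr}

\begin{proof}
Fix $s\in(0,t]$ and a cube $Q$ of side $1$. We apply \eqref{eq:change} with $g=\mathsf m(t-s,\cdot)$, and then Lemma \ref{lem:ball} with $R=\sqrt d\,s$. Since $\sin s\geq s/2$ on $(0,1]$, this gives
\[
\int_Q\mathsf m\big(t-s,Z_t(s;x,v)\big)\,dv\leq Cs^{-d}s^{d-5/4}=Cs^{-5/4}.
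\]
By Fubini's theorem, $\int_QG_t(x,v)\,dv\leq C\int_0^1s^{-3/4}ds\leq C$. Now sum over the unit cubes centred at the points of $\Z^d$, using that $\jv$ is comparable to $\langle v_Q\rangle$ on $Q$ and that $N>d$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:modulus}}\label{sec:pf}

We first show that, for a second order equation, a coefficient of size $\ell^2$ in a weighted $L^1$ norm produces growth of order only $e^{O(\ell)}$.

\begin{lem}\label{lem:ode}
Let $0<t\leq1$ and $0<\delta\leq e^{-16}$, and put $\ell:=\log(1/\delta)$. Let $a\geq0$ be bounded and measurable, and let $z\in C^2([0,t];\R^d)$ satisfy
\[
|z(0)|=\delta,\qquad\dot z(0)=0,\qquad|\ddot z|\leq\min\{2b,\ a|z|\},\qquad\int_0^t\sqrt s\,a(s)\,ds\leq\frac{\ell^2}{128}.
\]
Then $|z(t)|+|\dot z(t)|\leq C_d\,\ell\,\delta^{1/4}$.
\end{lem}

\begin{proof}
Put $\sigma:=\sqrt\delta$. For $s\leq\min\{\sigma,t\}$, the bound $|\ddot z|\leq2b$ gives
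\begin{equation}\label{eq:early}
|\dot z(s)|\leq2b\sqrt\delta,\qquad|z(s)|\leq(1+b)\delta .
\end{equation}
This settles the case $t\leq\sigma$. If $t>\sigma$, define on $[\sigma,t]$
\[
\lambda(s):=\frac{\ell}{16\sqrt s}\geq1,\qquad h(s):=\lambda(s)|z(s)|+|\dot z(s)| .
\]
The function $h$ is Lipschitz and $\lambda$ is decreasing, so that almost everywhere
\[
\dot h\leq\lambda|\dot z|+a|z|\leq\Big(\lambda+\frac a\lambda\Big)h .
\]
We have $\int_\sigma^t\lambda\,ds\leq\ell/8$ and $\int_\sigma^t(a/\lambda)\,ds\leq(16/\ell)(\ell^2/128)=\ell/8$. Also $h(\sigma)\leq C_d\,\ell\sqrt\delta$, by \eqref{eq:early}. Gr\"onwall's inequality now gives
\[
|z(t)|+|\dot z(t)|\leq h(t)\leq C_d\,\ell\sqrt\delta\,e^{\ell/4}=C_d\,\ell\,\delta^{1/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modulus}]
Put $L:=\|f_0\|_N$, $\delta:=|x-x'|$ and $\ell:=\log(1/\delta)$. For $t=0$ the density is Lipschitz with constant $CL$, and for $\delta>e^{-16}$ the claim follows from $|\rho_\vp|\leq CL$ (Proposition \ref{pr:app}). So let $t>0$ and $\delta\leq e^{-16}$.

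For $v\in\R^d$, put $z(s):=Z_t(s;x,v)-Z_t(s;x',v)$. Then $|z(0)|=\delta$ and $\dot z(0)=0$. By \eqref{eq:mono} and \eqref{eq:max}, we have $|\ddot z|\leq\min\{2b,a_v|z|\}$, where
\[
a_v(s):=C_d\,\Big(\mathsf m\big(t-s,Z_t(s;x,v)\big)+\mathsf m\big(t-s,Z_t(s;x',v)\big)\Big).
\]
Define the set of exceptional velocities
\[
\mathcal B:=\Big\{v\in\R^d:\ \int_0^t\sqrt s\,a_v(s)\,ds>\frac{\ell^2}{128}\Big\}.
\]

\noindent\emph{I. Exceptional velocities.} The integral in the definition of $\mathcal B$ equals $C_d(G_t(x,v)+G_t(x',v))$. Proposition \ref{pr:G} and Chebyshev's inequality give $\int_{\mathcal B}\jv^{-N}dv\leq C\ell^{-2}$. Since $|f_\vp|\leq CL\jv^{-N}$, it follows that
\[
\int_{\mathcal B}|f_\vp(t,x,v)-f_\vp(t,x',v)|\,dv\leq CL\,\ell^{-2}.
\]

\noindent\emph{II. The remaining velocities.} If $v\notin\mathcal B$, then Lemma \ref{lem:ode} applies. By \eqref{eq:rep}, \eqref{eq:free} and the mean value inequality \eqref{eq:mv},
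\[
|f_\vp(t,x,v)-f_\vp(t,x',v)|\leq CL\jv^{-N}\big(|z(t)|+|\dot z(t)|\big)\leq CL\jv^{-N}\ell\,\delta^{1/4}.
\]
We integrate this in $v$ and add the two contributions. As $\ell\,\delta^{1/4}\leq C\ell^{-2}$, we obtain \eqref{eq:modulus}.
\end{proof}

\subsection{The Solution Operator of the Monge--Amp\`ere Equation}

We rely on the following known results.

\begin{thm}\label{thm:MA}
Let $0<m\leq1$ and $0<\alpha<1$. Let $\rho\in C^{0,\alpha}(\T^d)$ have mean $1$ and satisfy $m\leq\rho\leq1/m$. There is a unique $\vp=:\mathcal S[\rho]\in\K$ with $\det(I+D^2\vp)=\rho$, and it has the following properties.
\begin{itemize}
\item[(a)] For each integer $k\geq0$, if $\rho\in C^{k,\alpha}$, then $\|\vp\|_{C^{k+2,\alpha}}$ is bounded in terms of $d$, $m$, $k$, $\alpha$ and $\|\rho\|_{C^{k,\alpha}}$.
\item[(b)] There are $p>1$ and $A>0$, depending only on $d$ and $m$, such that $\|D^2\vp\|_{L^p(\T^d)}\leq A$.
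\item[(c)] If $\rho$ has a modulus of continuity $\omega$ with $\int_0^1\omega(r)\,dr/r<\infty$, then $\|D^2\vp\|_{L^\infty}\leq K$, where $K$ depends only on $d$, $m$ and $\omega$.
\end{itemize}
\end{thm}

Existence, uniqueness and (a) are due to Caffarelli \cite{Caf90} and, on the torus, to Cordero-Erausquin \cite{CE99}. Part (b) is due to De Philippis, Figalli and Savin \cite{DFS13} and to Schmidt \cite{Sch13}. Part (c) is due to Wang \cite{Wan92}; see also \cite{JW07}, and \cite{Loe06} for its use on the torus.

The estimates in these references are interior estimates on sections. They apply uniformly on $\T^d$ because $\Phi=\vp+\frac12|x|^2$ is a convex solution on all of $\R^d$ with $|\nabla\Phi-x|\leq b$. Indeed, this bound places the section of height $1$ at any point between two balls about that point whose radii depend only on $d$. For $d=1$ the theorem is trivial.

\begin{cor}\label{cor:S}
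For $\Lambda>0$, let $\mathcal R$ be the set of $\Lambda$-Lipschitz functions $\rho$ on $\T^d$ of mean $1$ with $m\leq\rho\leq1/m$, endowed with the uniform norm. Then $\mathcal S:\mathcal R\to C^2(\T^d)$ is uniformly continuous and has compact range.
\end{cor}

\begin{proof}
Let $\rho_j\to\rho$ in $\mathcal R$. By (a), the sequence $\mathcal S[\rho_j]$ is bounded in $C^{2,1/2}$, and hence precompact in $C^2$. Each of its limit points lies in $\K$ and solves the equation with right-hand side $\rho$, so it equals $\mathcal S[\rho]$. Thus $\mathcal S$ is continuous on $\mathcal R$, which is compact.
\end{proof}

\section{Existence and Uniqueness of Classical Solutions of VMA}\label{sec:ex}

A classical solution is a fixed point of the operator
\[
\mathcal W[\vp](t):=\mathcal S[\rho_\vp(t)] .
\]
We first find such a fixed point on a short interval and then prove a stability estimate. The main results are assembled at the end of the section.

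\subsection{The Fixed Point Argument}

\begin{pr}\label{pr:loc}
Let $L,m_0>0$. There is $\tau=\tau(d,N,L,m_0)\in(0,1]$ such that every probability density $f_0\in\XN$ with $\|f_0\|_N\leq L$ and $\rho_0\geq m_0$ gives rise to a classical solution on $[0,\tau)$.
\end{pr}

\begin{proof}
\emph{I. Choice of the set.} Let $C_0$ be the constant of Proposition \ref{pr:app}, and put
\[
\tau:=\min\Big\{1,\frac{m_0}{2C_0L}\Big\},\qquad m:=\min\Big\{\frac{m_0}2,\frac1{C_0L}\Big\}.
\]
By that proposition, for every $\vp\in C([0,\tau];\K)$ the density $\rho_\vp(t)$ has mean $1$ and lies between $m$ and $1/m$. We choose the remaining constants in the following order. First, Theorem \ref{thm:MA}(b) provides $p$ and $A$ from $m$. Next, Theorem \ref{thm:modulus} provides the modulus
\[
\omega(r):=\frac{C(d,N,p,A)\,L}{\log^2(e+r^{-1})},
\]
which satisfies $\int_0^1\omega(r)\,dr/r<\infty$. Lastly, Theorem \ref{thm:MA}(c) provides $K$ from $m$ and $\omega$. The set
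\[
\mathcal D:=\Big\{\vp\in C([0,\tau];\K)\ :\ \|D^2\vp(t)\|_{L^p}\leq A,\ \ \|D^2\vp(t)\|_{L^\infty}\leq K\ \text{ for all }t\Big\}
\]
is a non-empty closed convex subset of the Banach space $C([0,\tau];C^2(\T^d))$.

\smallskip\noindent\emph{II. Invariance.} By Proposition \ref{pr:app}(ii), the densities $\rho_\vp$ with $\vp\in\mathcal D$ are Lipschitz in $(t,x)$, with a common constant $\Lambda$. By Corollary \ref{cor:S}, $\mathcal W[\vp]$ is therefore well defined and belongs to $C([0,\tau];\K)$. It satisfies the $L^p$ bound by the choice of $A$. Theorem \ref{thm:modulus} shows that $\rho_\vp(t)$ has modulus $\omega$, so $\mathcal W[\vp]$ satisfies the $L^\infty$ bound by the choice of $K$. Thus $\mathcal W(\mathcal D)\subset\mathcal D$.

\smallskip\noindent\emph{III. Compactness and continuity.} By Corollary \ref{cor:S}, the curves $\mathcal W[\vp]$ with $\vp\in\mathcal D$ are equicontinuous in $t$ and take values in one compact subset of $C^2(\T^d)$. Hence $\mathcal W(\mathcal D)$ is precompact, by the Arzel\`a--Ascoli theorem. Proposition \ref{pr:app}(iii) and Corollary \ref{cor:S} show that $\mathcal W$ is continuous on $\mathcal D$. Schauder's theorem gives a fixed point $\vp$, and $(f_\vp,\vp)$ is the required solution.
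\end{proof}

\subsection{The Stability Estimate}

The next definition covers both weak solutions and the particle scheme. The laws of positions are taken modulo $\Z^d$, and $\|\cdot\|$ denotes the $L^2$ norm on the underlying probability space.

\begin{de}\label{de:lag}
Let $\nu$ be a probability measure on $\T^d$. A \emph{Lagrangian solution with background $\nu$} on $[0,T]$ is a triple of jointly measurable $\R^d$-valued processes $(\wt X,\wt V,\wt Y)$, with $\|\wt V(0)\|<\infty$, such that:
\begin{itemize}
\item[(i)] almost surely, $\wt X$ and $\wt V$ are absolutely continuous in $t$, with $\frac{d}{dt}\wt X=\wt V$ and $\frac d{dt}\wt V=\wt Y-\wt X$;
\item[(ii)] for almost every $t$, the law of $\wt Y(t)$ is $\nu$ and $\|\wt Y(t)-\wt X(t)\|=W_2(\operatorname{law}\wt X(t),\nu)$.
\end{itemize}
We write $\wt f(t)$ for the law of $(\wt X(t),\wt V(t))$.
\end{de}

Every weak solution $(\wt f,\wt\vp)$ arises in this way, with $\nu=\Leb$. Indeed, by the superposition principle \cite[Theorem 8.2.1]{AGS08}, $\wt f(t)$ is the law at time $t$ of a random integral curve $(\wt X,\wt V)$ of the field $(v,\nabla\wt\vp)$. We lift $\wt X$ to $\R^d$ and set $\wt Y:=\wt X+\nabla\wt\vp(t,\wt X)$. Property (ii) then expresses the optimality of the map $\id+\nabla\wt\vp(t)$ on the torus \cite{CE99}.

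\begin{pr}\label{pr:stab}
Let $(f,\vp)$ be a classical solution on an interval containing $[0,T]$. Choose $\Lambda\geq1$ such that $\Lambda^{-1}I\leq I+D^2\vp\leq\Lambda I$ on $[0,T]\times\T^d$. Then every Lagrangian solution with background $\nu$ satisfies, for $0\leq t\leq T$,
\[
W_2\big(\wt f(t),f(t)\big)\leq e^{2\Lambda^2t}\Big(\sqrt2\,W_2\big(\wt f(0),f_0\big)+\Lambda t\,W_2(\nu,\Leb)\Big).
\]
\end{pr}

\begin{proof}
Put $w:=W_2(\nu,\Leb)$. After enlarging the probability space, we may choose $(X(0),V(0))$ with law $f_0$ such that
\[
\|X(0)-\wt X(0)\|^2+\|V(0)-\wt V(0)\|^2=W_2\big(\wt f(0),f_0\big)^2 .
\]
Let $(X,V)$ be the characteristic of $\vp$ with this initial value. Its law at time $t$ is $f(t)$.

\smallskip\noindent\emph{I. Comparison of the forces.} This step is a variant of a known stability inequality for optimal maps (see \cite{FT17,MBNW24}). Fix a time at which (ii) holds, and omit it from the notation. Let $\Phi:=\vp+\frac12|x|^2$, let $\Phi^*$ be its Legendre transform, and note that $\psi:=\Phi^*-\frac12|y|^2$ is periodic. Define
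\[
D(x,y):=\Phi(x)+\Phi^*(y)-x\cdot y=\vp(x)+\psi(y)+\tfrac12|x-y|^2 .
\]
The function $D(x,\cdot)$ attains its minimum value $0$ at $\nabla\Phi(x)$, and its Hessian lies between $\Lambda^{-1}I$ and $\Lambda I$. Therefore
\begin{equation}\label{eq:breg}
\frac1{2\Lambda}|y-\nabla\Phi(x)|^2\leq D(x,y)\leq\frac\Lambda2|y-\nabla\Phi(x)|^2 .
\end{equation}
The variable $\nabla\Phi(X)$ has law $\Leb$. On a further enlargement of the probability space there is thus a variable $\widehat Y$ with law $\nu$ and $\|\widehat Y-\nabla\Phi(X)\|=w$. By (ii), we have $\|\wt Y-\wt X\|\leq\|\widehat Y-\wt X\|$ and $\E\,\psi(\wt Y)=\E\,\psi(\widehat Y)$. Hence $\E\,D(\wt X,\wt Y)\leq\E\,D(\wt X,\widehat Y)$, and \eqref{eq:breg} gives
\[
\|\wt Y-\nabla\Phi(\wt X)\|\leq\Lambda\|\widehat Y-\nabla\Phi(\wt X)\|\leq\Lambda w+\Lambda^2\|X-\wt X\| .
\]

\noindent\emph{II. Conclusion.} We have
\[
\tfrac d{dt}(\wt V-V)=\big(\wt Y-\nabla\Phi(\wt X)\big)+\big(\nabla\vp(\wt X)-\nabla\vp(X)\big),
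\]
and $|D^2\vp|\leq\Lambda$. By Step I and Minkowski's inequality, the quantity $e(t):=\|X-\wt X\|+\|V-\wt V\|$ satisfies
\[
e(t)\leq e(0)+\Lambda wt+2\Lambda^2\int_0^te(s)\,ds .
\]
Since $W_2(\wt f(t),f(t))\leq e(t)$ and $e(0)\leq\sqrt2\,W_2(\wt f(0),f_0)$, the claim follows from Gr\"onwall's inequality.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{thm:vac}]
\emph{I. The maximal solution.} Proposition \ref{pr:loc} gives a classical solution for a short time. By Proposition \ref{pr:stab} with $\nu=\Leb$, every weak solution with the same datum agrees with a classical solution for as long as the latter exists. In particular classical solutions are unique, and they can be joined to form a maximal one on an interval $[0,T^*)$.

\smallskip\noindent\emph{II. Continuation.} Suppose that $T^*<\infty$ and that $\rho\geq m_0>0$ on $[0,T^*)\times\T^d$. Put $t_0:=\max\{0,T^*-1\}$. We regard $f(t_0)\in\XN$ as the initial datum, and apply the results of Section \ref{sec:ops} on $[t_0,t_1]$ for an arbitrary $t_1\in(t_0,T^*)$. None of the following bounds depends on $t_1$.

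By Proposition \ref{pr:app}(i), $\rho$ is bounded above. Since $\vp(t)=\mathcal S[\rho(t)]$, Theorem \ref{thm:MA}(b) bounds $D^2\vp(t)$ in $L^p$ for some $p>1$. Theorem \ref{thm:modulus} then gives a Dini modulus for $\rho(t)$, and Theorem \ref{thm:MA}(c) bounds $D^2\vp(t)$ in $L^\infty$. By Proposition \ref{pr:app}(ii), we conclude that
\[
L:=\sup_{t_0\leq t<T^*}\|f(t)\|_N<\infty .
\]
Proposition \ref{pr:loc} now restarts the solution from any $t\in[t_0,T^*)$ for a time $\tau(d,N,L,m_0)$ which is independent of $t$. For $t$ close to $T^*$, this contradicts maximality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{I. Absence of vacuum.} Along a characteristic of the maximal solution, $f$ is constant and the velocity changes by at most $bt$ in time $t$. Therefore
\[
\rho(t,x)\geq\int_{|v|\leq1}f(t,x,v)\,dv\geq|B_1|\,\min\big\{f_0(y,w):y\in\T^d,\ |w|\leq1+bt\big\}.
\]
The right-hand side is bounded away from zero on bounded time intervals. Theorem \ref{thm:vac} gives $T^*=\infty$, together with uniqueness.

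\smallskip\noindent\emph{II. Smoothness in $x$ and $v$.} Suppose that $f_0$ is smooth with rapidly decaying derivatives, and fix $T>0$. On $[0,T]$ the density is Lipschitz and bounded away from zero, so $\vp(t)$ is bounded in $C^{2,1/2}$ by Theorem \ref{thm:MA}(a).

Assume that $\nabla\vp(t)$ is bounded in $C^{j,1/2}$ for some $j\geq1$. By differentiating \eqref{eq:back} and using Gr\"onwall's inequality, the derivatives in $(x,v)$ of orders $1$ to $j$ of the backward flow are bounded and uniformly $\frac12$-H\"older. The chain rule in \eqref{eq:rep}, together with \eqref{eq:free}, then bounds $\rho(t)$ in $C^{j,1/2}$. By Theorem \ref{thm:MA}(a), $\nabla\vp(t)$ is bounded in $C^{j+1,1/2}$. By induction, all spatial derivatives of $\vp$ are bounded, and all derivatives of $f$ in $(x,v)$ decay rapidly in $v$, uniformly on $[0,T]$. By interpolation, these derivatives are continuous in $t$ in the corresponding norms.

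\smallskip\noindent\emph{III. Smoothness in $t$.} The derivative of the map $\vp\mapsto\det(I+D^2\vp)$ is $\chi\mapsto\operatorname{div}(\cof(I+D^2\vp)\nabla\chi)$. When $\vp$ is smooth and $I+D^2\vp>0$, this is an isomorphism between the zero-mean subspaces of $C^{k+2,1/2}$ and $C^{k,1/2}$, for each $k$. By the inverse function theorem, $\mathcal S$ is a smooth map in these norms near each $\rho(t)$. Suppose that $f$ and $\vp$ are $C^j$ in time, with values in rapidly decaying smooth functions and in $C^\infty(\T^d)$ respectively. Then \eqref{eq:V} shows that $f$, and hence $\rho$, is $C^{j+1}$ in time. The same then holds for $\vp=\mathcal S[\rho]$, and the proof is complete by induction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mf}]
Give $\{1,\dots,n\}$ the uniform probability, and set $(\wt X,\wt V,\wt Y):=(x_i,\dot x_i,\hat y_i)$ at the sample point $i$. By Birkhoff's theorem, an optimal assignment is an optimal coupling of the two empirical measures. We thus have a Lagrangian solution with background $\nu^n$, and Proposition \ref{pr:stab} applies.
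\end{proof}

\begin{rmk}\label{rmk:vac}
The case $T^*<\infty$ of Theorem \ref{thm:vac} does occur. Let $\chi_1+\chi_2=1$ be a smooth partition of unity on $\T$, supported within distance $\frac13$ of $0$ and of $\frac12$ respectively. Let $g$ be a smooth probability density supported in $B_1$, and take
\[
f_0(x,v):=\chi_1(x_1)\,g(v)+\chi_2(x_1)\,g(v-Re_1).
\]
Then $\rho_0=1$. If the classical solution exists at $t=1/(2R)$, then by \eqref{eq:free} all of its mass has $x_1$ within distance $\frac13+t+\frac12bt^2$ of $0$ in $\T$. For large $R$ this distance is less than $\frac12$, so $\rho(t)$ vanishes somewhere. Hence $T^*\leq1/(2R)$.
\end{rmk}

\section{Closing Remarks}\label{sec:concl}

We have shown that classical solutions of VMA on the torus persist for as long as the Monge--Amp\`ere equation remains non-degenerate, and for all time when the datum is positive. Remark \ref{rmk:vac} shows that degeneracy can occur for other data. It does not show that the force then ceases to be Lipschitz, and we leave that question open. Our bounds are also not uniform in time, or in the parameter $\varepsilon$ of \cite{BL04}.

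The sign of the force is essential in Proposition \ref{pr:H}. With the opposite sign, which corresponds to Monge--Amp\`ere gravitation \cite{Bre11}, trajectories leaving one point may refocus after an arbitrarily short time, and our proof does not apply. Nor does it apply to the semi-geostrophic equations, in which the density is itself transported and there is no average over velocities.

\appendix

\section{Auxiliary Results: estimates for the linear Vlasov equation}\label{sec:app}

\begin{pr}\label{pr:app}
There is $C_0=C_0(d,N)$ with the following property. Let $0<\tau\leq1$, $\vp\in C([0,\tau];\K)$ and $f_0\in\XN$, and put $L:=\|f_0\|_N$. Then $f_\vp(t)$ has the same integral as $f_0$, and the following hold on $[0,\tau]$.
\begin{itemize}
\item[(i)] $|f_\vp|\leq C_0L\jv^{-N}$, \ $|\rho_\vp|\leq C_0L$, \ and \ $|\rho_\vp(t,x)-\rho_0(x)|\leq C_0Lt$.
\item[(ii)] If $|D^2\vp|\leq K$, then $\|f_\vp(t)\|_N\leq C_0e^KL$, and $\rho_\vp$ is Lipschitz in $(t,x)$ with constant $C_0e^KL$.
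\item[(iii)] If $|D^2\vp|\leq K$ and $\bar\vp\in C([0,\tau];\K)$, then $\|\rho_\vp-\rho_{\bar\vp}\|_{L^\infty}\leq C_0e^KL\,\|\nabla\vp-\nabla\bar\vp\|_{L^\infty}$.
\end{itemize}
\end{pr}

\begin{proof}
The field $(v,\nabla\vp)$ is divergence free, so its flow preserves volume and the integral is conserved. Below, $C$ depends only on $d$ and $N$. The weight $\langle w\rangle$ is comparable to $\jv$ on the ball $|w-v|\leq b$. Hence, for $w,w'$ in this ball and any $y,y'\in\R^d$,
\begin{equation}\label{eq:mv}
|f_0(y,w)|\leq CL\jv^{-N},\qquad|f_0(y,w)-f_0(y',w')|\leq CL\jv^{-N}\big(|y-y'|+|w-w'|\big).
\end{equation}

(i) By \eqref{eq:free}, the velocity $-\dot Z(t)$ lies in this ball, and $|Z(t)-x|+|\dot Z(t)+v|\leq C\jv t$. So \eqref{eq:mv} gives $|f_\vp|\leq CL\jv^{-N}$ and $|f_\vp(t,x,v)-f_0(x,v)|\leq CLt\jv^{1-N}$. Both bounds are integrable in $v$.

(ii) A derivative $\xi$ of $Z$ with respect to $x$ or $v$ satisfies $|\ddot\xi|\leq K|\xi|$. Gr\"onwall's inequality gives $|\xi|+|\dot\xi|\leq Ce^K$ on $[0,t]$, and the chain rule in \eqref{eq:rep} bounds $\|f_\vp(t)\|_N$. By \eqref{eq:V}, we also have $|\partial_tf_\vp|\leq Ce^KL\jv^{1-N}$. Integration in $v$ gives the Lipschitz bound.

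(iii) The difference $z$ of the two backward characteristics satisfies $z(0)=\dot z(0)=0$ and $|\ddot z|\leq K|z|+\|\nabla\vp-\nabla\bar\vp\|_{L^\infty}$. Thus $|z|+|\dot z|\leq Ce^K\|\nabla\vp-\nabla\bar\vp\|_{L^\infty}$, and the claim follows from \eqref{eq:mv}.
\end{proof}

\begin{thebibliography}{MBNW24}
\small

\bibitem[AGS08]{AGS08} L.~Ambrosio, N.~Gigli and G.~Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. Second edition, Birkh\"auser, 2008.

\bibitem[BD85]{BD85} C.~Bardos and P.~Degond. Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 2:101--118, 1985.

\bibitem[BL04]{BL04} Y.~Brenier and G.~Loeper. A geometric approximation to the Euler equations: the Vlasov--Monge--Amp\`ere system. \emph{Geom. Funct. Anal.}, 14:1182--1218, 2004.

\bibitem[BR91]{BR91} J.~Batt and G.~Rein. Global classical solutions of the periodic Vlasov--Poisson system in three dimensions. \emph{C. R. Acad. Sci. Paris S\'er. I}, 313:411--416, 1991.

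\bibitem[Bre00]{Bre00} Y.~Brenier. Derivation of the Euler equations from a caricature of Coulomb interaction. \emph{Comm. Math. Phys.}, 212:93--104, 2000.

\bibitem[Bre11]{Bre11} Y.~Brenier. A modified least action principle allowing mass concentrations for the early universe reconstruction problem. \emph{Confluentes Math.}, 3:361--385, 2011.

\bibitem[Caf90]{Caf90} L.~A. Caffarelli. Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation. \emph{Ann. of Math.}, 131:135--150, 1990.

\bibitem[CDL08]{CDL08} G.~Crippa and C.~De~Lellis. Estimates and regularity results for the DiPerna--Lions flow. \emph{J. Reine Angew. Math.}, 616:15--46, 2008.

\bibitem[CE99]{CE99} D.~Cordero-Erausquin. Sur le transport de mesures p\'eriodiques. \emph{C. R. Acad. Sci. Paris S\'er. I}, 329:199--202, 1999.

\bibitem[CJ10]{CJ10} N.~Champagnat and P.-E. Jabin. Well posedness in any dimension for Hamiltonian flows with non $BV$ force terms. \emph{Comm. Partial Differential Equations}, 35:786--816, 2010.

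\bibitem[DFS13]{DFS13} G.~De~Philippis, A.~Figalli and O.~Savin. A note on interior $W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation. \emph{Math. Ann.}, 357:11--22, 2013.

\bibitem[FJM16]{FJM16} A.~Figalli, Y.~Jhaveri and C.~Mooney. Nonlinear bounds in H\"older spaces for the Monge--Amp\`ere equation. \emph{J. Funct. Anal.}, 270:3808--3827, 2016.

\bibitem[FT17]{FT17} M.~Feldman and A.~Tudorascu. The semi-geostrophic system: weak-strong uniqueness under uniform convexity. \emph{Calc. Var. Partial Differential Equations}, 56, 2017.

\bibitem[Hos75]{Hos75} B.~J. Hoskins. The geostrophic momentum approximation and the semi-geostrophic equations. \emph{J. Atmos. Sci.}, 32:233--242, 1975.

\bibitem[Iac22]{Iac22} M.~Iacobelli. A new perspective on Wasserstein distances for kinetic problems. \emph{Arch. Ration. Mech. Anal.}, 244:27--50, 2022.

\bibitem[JW07]{JW07} H.-Y. Jian and X.-J. Wang. Continuity estimates for the Monge--Amp\`ere equation. \emph{SIAM J. Math. Anal.}, 39:608--626, 2007.

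\bibitem[Loe05]{Loe05} G.~Loeper. Quasi-neutral limit of the Euler--Poisson and Euler--Monge--Amp\`ere systems. \emph{Comm. Partial Differential Equations}, 30:1141--1167, 2005.

\bibitem[Loe06]{Loe06} G.~Loeper. A fully nonlinear version of the incompressible Euler equations: the semigeostrophic system. \emph{SIAM J. Math. Anal.}, 38:795--823, 2006.

\bibitem[LP91]{LP91} P.-L. Lions and B.~Perthame. Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system. \emph{Invent. Math.}, 105:415--430, 1991.

\bibitem[LW19]{LW19} S.~Lisai and M.~Wilkinson. Smooth solutions of the surface semi-geostrophic equations. \emph{Calc. Var. Partial Differential Equations}, 59(1); arXiv:1902.05303, 2019.

\bibitem[MBNW24]{MBNW24} T.~Manole, S.~Balakrishnan, J.~Niles-Weed and L.~Wasserman. Plugin estimation of smooth optimal transport maps. \emph{Ann. Statist.}, 52:966--998, 2024.

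\bibitem[Mio16]{Mio16} E.~Miot. A uniqueness criterion for unbounded solutions to the Vlasov--Poisson system. \emph{Comm. Math. Phys.}, 346:469--482, 2016.

\bibitem[Pfa92]{Pfa92} K.~Pfaffelmoser. Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data. \emph{J. Differential Equations}, 95:281--303, 1992.

\bibitem[Sch13]{Sch13} T.~Schmidt. $W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation. \emph{Adv. Math.}, 240:672--689, 2013.

\bibitem[TT22]{TT22} E.~Tadmor and C.~Tan. Critical threshold for global regularity of the Euler--Monge--Amp\`ere system with radial symmetry. \emph{SIAM J. Math. Anal.}, 54:4277--4296, 2022.

\bibitem[Wan92]{Wan92} X.-J. Wang. Remarks on the regularity of Monge--Amp\`ere equations. In \emph{Proceedings of the International Conference on Nonlinear P.D.E. (Hangzhou, 1992)}, 257--263.

\bibitem[Wan95]{Wan95} X.-J. Wang. Some counterexamples to the regularity of Monge--Amp\`ere equations. \emph{Proc. Amer. Math. Soc.}, 123:841--845, 1995.

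\end{thebibliography}

\end{document}
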